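\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\O{\Omega}
\def\e{\epsilon}
\def\d{\delta}
\def\p{\partial}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\cG{\mathcal G}
\def\cN{\mathcal N}
\def\cY{\mathcal Y}
\def\cD{\mathcal D}
\def\cK{\mathcal K}
\def\rb{\bar\rho}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\Res{\operatorname{Res}}

\title[Fermi's Golden Rule for All but Countably Many Masses]
{Fermi's Golden Rule and $H^1$ Scattering for Nonlinear Klein-Gordon Equations for All but Countably Many Masses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

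\begin{abstract}
Small solutions of a nonlinear Klein-Gordon equation with a trapping potential are known to decay if a nonlinear \textit{Fermi's golden rule} is assumed. We prove this rule. It holds for every smooth exponentially decaying potential on $\R^3$, every nonlinearity $\lambda u^3+O(u^4)$ with $\lambda\neq0$, and every mass outside a closed countable set. The number, frequencies and multiplicities of the bound states are arbitrary. The proof continues the radiation amplitudes analytically to mass zero, where they have a logarithmic branch point with an explicit leading coefficient. For these masses, if zero energy is regular, we deduce that all small finite energy solutions scatter, and we obtain decay rates for localized data.
\end{abstract}

\section{Introduction and Statement of Main Results}

A bound state of a linear wave equation oscillates forever. A nonlinearity is expected to turn it into a metastable state, which slowly radiates its energy away. The theorems on this decay assume that certain coupling coefficients do not vanish. The purpose of this paper is to prove that assumption.

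\subsection{Physical Motivation}
Fermi's golden rule expresses the decay rate of a state as the square of its coupling to the continuum at the same energy. For a field of mass $m$, a bound state has frequency $\O<m$ and cannot radiate directly. It radiates through the first of its harmonics that exceeds $m$. With several bound states, combinations of their frequencies also take part. The coupling for a high harmonic is a sum over all the ways of building it from lower ones. These contributions have no common sign, and nothing obvious prevents them from cancelling.

\subsection{Mathematical Motivation}
We consider real solutions of
\begin{equation}\label{KG}
\p_t^2u-\Delta u+V(x)u+m^2u=f(u),\qquad (u,\p_tu)|_{t=0}=(u_0,u_1),\qquad x\in\R^3 .
\end{equation}
Put $H=-\Delta+V$ and $B^2=H+m^2$. The nonlinear golden rule was introduced by Sigal \cite{Si}. Soffer and Weinstein \cite{SW}, followed by An and Soffer \cite{AS}, proved the following.

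\begin{theorem}[\cite{SW,AS}]\label{old}
Let $f(u)=\lambda u^3$, let $V$ be sufficiently regular and decaying, and let zero be neither an eigenvalue nor a resonance of $H$. Suppose that $B^2$ has exactly one eigenvalue $\O^2\in(0,m^2)$, that it is simple with eigenfunction $\psi$, and that
$\langle\d(B-3\O)\psi^3,\psi^3\rangle>0$.
Then small regular localized solutions are $O(t^{-1/4})$, this rate is attained, and the solutions scatter in $H^1$.
\end{theorem}

Bambusi and Cuccagna \cite{BC} proved scattering in the energy space with any number of possibly degenerate eigenvalues. Lei, Liu and Yang \cite{LLY1,LLY2} obtained sharp decay rates for the cubic equation in that generality. These works assume golden rules of higher order. The rule is also assumed in related problems \cite{LP,CMS,CDKP}.

Bambusi and Cuccagna describe the rule as their most significant hypothesis and expect it to hold quite generally. They verify it when all eigenvalues are simple and the Taylor coefficients of $f$ avoid certain hypersurfaces \cite[Section 2]{BC}. This does not decide the question for a given nonlinearity such as $\lambda u^3$, nor for degenerate eigenvalues, which occur naturally for radial potentials. The survey \cite{CM2} discusses the same gap for Schr\"odinger equations.

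\subsection{Main Results}
We use the following hypotheses.
\begin{itemize}
\item[(V1)] $V$ is real and smooth, and for some $b>0$ we have $|\p^\gamma V|\le C_\gamma e^{-b|x|}$ for all $\gamma$.
\item[(V2)] Zero is neither an eigenvalue nor a resonance of $H$.
\item[(F)] $f\in C^\infty(\R;\R)$, $f(u)=\lambda u^3+O(u^4)$ near $0$ with $\lambda\ne0$, and $|f'(u)|\le Cu^2$.
\end{itemize}
Let $-\kappa_1^2<\dots<-\kappa_n^2$, with $\kappa_j>0$ and $n\ge1$, be the distinct negative eigenvalues of $H$. Let $E_j$ be the complex eigenspaces, $P_d$ the projection onto their sum, and $P_c=1-P_d$. For $m>\kappa_1$ put $\O_j=(m^2-\kappa_j^2)^{1/2}$ and $\O=(\O_1,\dots,\O_n)$.

Let $\sum_{k\geq3}f_ku^k$ be the Taylor series of $f$, and let $k_*\le\infty$ be the least even $k$ with $f_k\ne0$. A positive integer is \emph{admissible} if it is odd or at least $k_*$. An index $\alpha\in\mathbb N_0^n$ is admissible if $|\alpha|=\sum\alpha_j$ is. For $f=\lambda u^3$, admissible means odd. If $f_k\neq0$, a sum of $k$ admissible indices is admissible.

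An admissible $\alpha$ is \emph{resonant} if $\alpha\cdot\O>m$. Let $\cM$ be the set of minimal resonant indices for the componentwise order. Let $N$ be the least admissible integer with $N\O_1>m$. Then $3\le|\mu|\le N$ for $\mu\in\cM$. The usual nonresonance condition is
\begin{equation}\tag{NR}
l\cdot\O\notin\{0,m,-m\}\qquad\text{for } l\in\mathbb Z^n,\quad 0<\textstyle\sum|l_j|\le 2N .
\end{equation}
Given $\psi=(\psi_1,\dots,\psi_n)$ with $\psi_j\in E_j$, insert $\sum_\alpha e^{i\alpha\cdot\O t}u_\alpha$ into \eqref{KG}, with $u_{e_j}=\psi_j$ for the unit vectors $e_j$. For $|\alpha|\geq3$ this gives
\begin{equation}\label{rec}
\big(B^2-(\alpha\cdot\O)^2\big)u_\alpha=G_\alpha:=\sum_{k\ge3}f_k\sum_{\alpha_1+\dots+\alpha_k=\alpha}u_{\alpha_1}\cdots u_{\alpha_k},
\end{equation}
where all indices are admissible. Under (NR) this determines $u_\alpha\in L^2$ for nonresonant $\alpha$, and hence $G_\mu=G_\mu(\psi)$ for $\mu\in\cM$. The golden rule is the condition that, for every $\mu\in\cM$,
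\begin{equation}\tag{FGR}
\Gamma_\mu(\psi):=\langle\d(B-\mu\cdot\O)G_\mu,G_\mu\rangle>0
\quad\text{whenever }\psi_j\ne0\text{ for all $j$ with }\mu_j>0 .
\end{equation}

\begin{theorem}[Fermi's Golden Rule]\label{T1}
Assume (V1) and (F). There is a countable, relatively closed set $\mathcal E\subset(\kappa_1,\infty)$ such that (NR) and (FGR) hold for every $m\in(\kappa_1,\infty)\setminus\mathcal E$.
\end{theorem}

Write $\vec u=(u,\p_tu)$. Constants below may depend on $V$, $f$ and $m$.

\begin{theorem}[Forward $H^1$ Scattering]\label{T2}
Assume (V1), (V2), (F) and $m\in(\kappa_1,\infty)\setminus\mathcal E$. If $\d=\|(u_0,u_1)\|_{H^1\times L^2}$ is small enough, the solution is global and
$\int_0^\infty\|P_d\vec u(t)\|_{L^2}^{2N}dt\lesssim\d^2$.
There exist $S_1\in P_cL^2$ and $S_2\in P_cH^1$ such that $u_L(t)=\frac{\sin Bt}{B}S_1+\cos Bt\,S_2$ satisfies
\[
\|\vec u(t)-\vec u_L(t)\|_{H^1\times L^2}\to0\qquad\text{as }t\to+\infty .
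\]
\end{theorem}

\begin{theorem}[Decay Rates]\label{T3}
Under the same hypotheses on $V,f,m$, put $K=4N+2$ and
\[
\d=\|u_0\|_{H^{K+1}\cap W^{6,1}}+\|u_1\|_{H^{K}\cap W^{4,1}},\qquad
\rb(t)=\frac{\d}{(1+\d^{2N-2}t)^{\frac1{2N-2}}}.
\]
If $\d$ is small enough, then for $t\ge0$
\[
\|P_d\vec u(t)\|_{L^2}\lesssim\rb(t),\qquad \|P_cu(t)\|_{L^\infty}\lesssim\d\langle t\rangle^{-3/2}+\rb(t)^3 .
\]
Suppose also that $|\mu|=N$ for all $\mu\in\cM$, and fix $c_0>0$. If $\|P_d\vec u(0)\|_{L^2}\ge c_0\d$ and $\d$ is small depending on $c_0$, then $\|P_d\vec u(t)\|_{L^2}\gtrsim\rb(t)$.
\end{theorem}

\begin{remark}
Theorem \ref{T1} is the main new result. Neither $V$ nor $f$ is perturbed, and no simplicity or symmetry is assumed. For $f=\lambda u^3$, scaling shows that at a fixed mass the rule holds for all but countably many of the dilates $\ell^2V(\ell x)$, $0<\ell<m/\kappa_1$.
\end{remark}

\begin{remark}
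Theorems \ref{T2} and \ref{T3} are unconditional versions of results in \cite{SW,AS,BC,LLY1,LLY2}. Those papers formulate the rule in terms of their own normal forms, so we give direct proofs from (FGR). The extra hypothesis for the lower bound holds if $n=1$, with any multiplicity, or if $3\O_1>m$. For the cubic equation, \cite{LLY2} proves a lower bound without it, under the golden rule assumed there.
\end{remark}

\subsection{On Soliton Resolution Conjecture}
Near $u=0$ the conjecture predicts that every solution is asymptotically a free wave. Theorem \ref{T2} confirms this, outside countably many masses, for every potential satisfying (V1) and (V2). In particular there are then no small breathers and no small quasi-periodic solutions. We make no claim about masses in $\mathcal E$ or about large data.

\subsection{Main Difficulties}
Three questions have to be answered.

\subsubsection{Question 1: Why does the coupling not vanish for all masses?}
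Using the mass to avoid resonances is standard \cite{Ba,BC}. The difficulty here is that $G_\mu$ depends on $m$ when $|\mu|>3$, and is not computable at any physical mass. We continue the far field amplitude of the harmonic $\mu$ past $m=\kappa_1$ and down to $m=0$. There the bound states become the waves $e^{-\kappa_j(t+r)}/r$, which travel together along the light cone. They interact over distances $r\sim m^{-2}$, and each cubic interaction contributes an integral like
\[
\int_1^\infty r^{-2}e^{-cm^2r}dr=1+cm^2\log m^2+O(m^2),\qquad c>0 .
\]
The highest power of the logarithm sees only the tails of the bound states, and its leading contributions all have the same sign. This resembles the mass singularities of Feynman amplitudes \cite{Ki}.

\subsubsection{Question 2: How can all directions in a degenerate eigenspace be treated at once?}
A nonradiating direction might vary with $m$. We eliminate $\psi$ with a resultant, and isolate the highest logarithm by going around $m^2=0$.

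\subsubsection{Question 3: How does (FGR) give decay?}
We use a refined profile, as in \cite{CM1,CMS}, and an auxiliary function $w$ of the kind used in \cite{AS}. Plancherel's theorem in time bounds $\|w\|_{L^2}^2$ from below by $\sum_\mu\int\Gamma_\mu\,dt$. Conservation of energy bounds it from above.

\section{Background}

\subsection{Setup}
Write $x=r\theta$ with $\theta\in S^2$. Let $\cL_1,\cL_2,\cL_3$ be the rotation fields, $\Delta_S=\sum\cL_i^2$, and let $\cL^\gamma$ denote any product of them. Let $X_\beta$ be the space of continuous $F$ with norm $\sup e^{\beta r}|F|<\infty$. Let $Y_\beta$ consist of those $F$ for which all $\cL^\gamma\p^{\gamma'}F$ lie in $X_\beta$. We say $F=O(h^{-C})$ in $Y_\beta$ if each of these norms is $O(h^{-C})$, with the same exponent $C$.

Let $R_0(\nu)$ be convolution with $e^{-\nu r}/(4\pi r)$. It commutes with $\p$ and $\cL_i$, and has the following properties, where $\beta>0$.
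\begin{itemize}
\item[(R1)] $R_0(\nu):X_\beta\to X_{\beta'}$ is bounded and holomorphic in $\nu$ if $\beta'\le\beta$ and $\re\nu>\max(\beta',-\beta)$. If $\re\nu\ge\beta+h$, its norm on $X_\beta$ is at most $h^{-2}$.
\item[(R2)] For $\re\nu>\max(\beta-b,-\beta)$, the operator $VR_0(\nu)$ is compact on $X_\beta$ and $(1+VR_0(\nu))^{-1}$ is meromorphic. It has no pole with $\re\nu\geq0$ outside $\{0,\kappa_1,\dots,\kappa_n\}$.
\item[(R3)] If $\nu>0$ and $0<h\le1$, then $|R_0(\nu)F|\lesssim h^{-3}\langle r\rangle^{-1}e^{-\nu r}\|F\|_{X_{\nu+h}}$. Moreover, for $F\in X_{\nu+h}$, $re^{\nu r}R_0(\nu)F\to\frac1{4\pi}\int e^{\nu\theta\cdot x'}F(x')dx'$ uniformly as $r\to\infty$.
\end{itemize}
Properties (R1) and (R3) follow from the kernel and the triangle inequality. Property (R2) follows from the analytic Fredholm theorem. Indeed, a null vector $F$ gives a solution $R_0(\nu)F$ of $(H+\nu^2)u=0$. This is an eigenfunction if $\re\nu>0$, and it vanishes if $\nu\in i\R\setminus0$ by the Agmon--Kato theorem \cite{Ag}.

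\begin{lemma}\label{tail}
Let $0\ne\psi\in E_j$. Then $\psi\in Y_{\kappa_j}$, and each $\cL^\gamma(re^{\kappa_jr}\psi)$ is bounded. As $r\to\infty$, $re^{\kappa_jr}\psi$ converges uniformly to a real analytic function $g_\psi\not\equiv0$ on $S^2$.
\end{lemma}

\begin{proof}
Write $\kappa=\kappa_j$. Iterating $\psi=-R_0(\kappa)V\psi$ and using elliptic regularity, we get $V\psi\in Y_{\kappa+b'}$ for every $b'<b$. Now (R3) gives the bounds and the limit
$g_\psi(\theta)=-\frac1{4\pi}\int e^{\kappa\theta\cdot x}V\psi\,dx$, which is analytic.

Suppose $g_\psi\equiv0$. The Fourier transform $\widehat{V\psi}(\zeta)$ is holomorphic for $|\im\zeta|<\kappa+b$ and vanishes on $i\kappa S^2$. This sphere is a maximally real submanifold of the connected complex manifold $\{\zeta\cdot\zeta=-\kappa^2,\ |\im\zeta|<\kappa+b\}$, so $\widehat{V\psi}$ vanishes on that manifold. Hence $\hat\psi=-\widehat{V\psi}/(\zeta\cdot\zeta+\kappa^2)$ is holomorphic in the tube, and rapidly decreasing in $\re\zeta$. Shifting contours gives $e^{\beta r}\psi\in L^2$ for some $\beta>\kappa$. This is impossible: by Froese and Herbst \cite{FH}, a nonzero eigenfunction with eigenvalue $-\kappa^2$ satisfies $\sup\{\beta:e^{\beta r}\psi\in L^2\}=\kappa$.
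\end{proof}

The functions $m,\O_1,\dots,\O_n$ of $m$ are linearly independent, since only $\O_j$ branches at $m=\kappa_j$. Also $N$ is locally bounded. So the set $\mathcal E_0$ where (NR) fails is locally finite in $(\kappa_1,\infty)$. Off $\mathcal E_0$, both $N$ and $\cM$ are locally constant.

\subsection{Key Resonant Damping Terms}
Fix $m_0\notin\mathcal E_0$ and $\mu\in\cM(m_0)$. Until the end of Section \ref{mono}, all indices $\alpha,\alpha_i$ are admissible and $\le\mu$.

Put $\nu_\alpha^2=m^2-(\alpha\cdot\O)^2$. For $m$ near $m_0$ we take $\nu_\alpha>0$ if $\alpha\ne\mu$, and $\nu_\mu=-i\varsigma$ with $\varsigma>0$. For $|\alpha|\geq3$, write \eqref{rec} as
\begin{equation}\label{FA}
F_\alpha=(1+VR_0(\nu_\alpha))^{-1}G_\alpha,\qquad u_\alpha=R_0(\nu_\alpha)F_\alpha,\qquad
A_\alpha(\theta):=\frac1{4\pi}\int e^{\nu_\alpha\theta\cdot x}F_\alpha\,dx .
\end{equation}
Thus $F_\alpha=G_\alpha-Vu_\alpha$, and $u_\mu$ is the outgoing solution. Convergence of the integrals is shown in Section \ref{cont}. The far field amplitude $A_\mu$ is a polynomial in $\psi$, homogeneous of degree $\mu_j$ in $\psi_j$.

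Since $V$ is real,
\[
\pi\langle\d(H-\varsigma^2)G_\mu,G_\mu\rangle=\im\int u_\mu\overline{G_\mu}=\im\int R_0(-i\varsigma)F_\mu\,\overline{F_\mu}=\varsigma\int_{S^2}|A_\mu|^2 .
\]
Therefore
\begin{equation}\label{Gam}
\Gamma_\mu(\psi)=\frac{2\varsigma\,\mu\cdot\O}{\pi}\int_{S^2}|A_\mu|^2d\theta .
\end{equation}

\section{Continuation in the Mass}\label{cont}

We regard $\e=m^2$ as a complex variable and keep $\psi$ fixed. For $\im\e\ge0$, choose $\O_j=(\e-\kappa_j^2)^{1/2}$ in the closed first quadrant. Expanding the square gives $\im(\alpha\cdot\O)^2\ge|\alpha|\im\e$. So we may choose $\nu_\alpha$ continuously in the closed fourth quadrant. We have $\nu_{e_j}=\kappa_j$. If $\im\e>0$ and $|\alpha|\ge3$, then $\nu_\alpha$ is holomorphic and lies in the open fourth quadrant.

\begin{lemma}\label{sub}
Let $0<\e\le m_0^2$. Then $\re\nu_\alpha>0$ for $\alpha\neq\mu$. If $\alpha=\alpha_1+\dots+\alpha_k$ with $k\ge2$, then
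\begin{equation}\label{subadd}
\re\nu_\alpha<\re\nu_{\alpha_1}+\dots+\re\nu_{\alpha_k}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\alpha\cdot\O=p+iq$ with $p,q\ge0$, and $\varrho=\re\nu_\alpha$. The ratio $p/m$ is nondecreasing in $m$. If $\alpha\ne\mu$, it is less than $1$ at $m_0$, by minimality of $\mu$ and (NR). Then $\re\nu_\alpha^2=m^2-p^2+q^2>0$, so $\varrho>0$.

Whenever $\varrho>0$, eliminating $\im\nu_\alpha$ from $\nu_\alpha^2=m^2-(p+iq)^2$ gives
\begin{equation}\label{iden}
(1-q^2/\varrho^2)(\varrho^2+p^2)=m^2 .
\end{equation}
Define $p_i,q_i,\varrho_i$ from $\alpha_i$ in the same way, and suppose $\varrho\ge\sum\varrho_i$. Choose $i$ with $q_i/\varrho_i$ maximal. Then $q/\varrho\le q_i/\varrho_i<1$, $\varrho>\varrho_i$ and $p\ge p_i$. So the left side of \eqref{iden} is strictly larger for $\alpha$ than for $\alpha_i$, a contradiction.
\end{proof}

For small real $\e>0$,
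\[
\nu_\alpha=\Big(\e+\big(\textstyle\sum_j\alpha_j\sqrt{\kappa_j^2-\e}\big)^2\Big)^{1/2}.
\]
This expression is holomorphic near $\e=0$, with
\begin{equation}\label{nu0}
\nu_\alpha(0)=\alpha\cdot\kappa,\qquad \nu_\alpha'(0)=\frac1{2\alpha\cdot\kappa}-\sum_j\frac{\alpha_j}{2\kappa_j}.
\end{equation}
The derivative is negative if $|\alpha|\ge3$. If $\alpha=\alpha_1+\dots+\alpha_k$ with $k\geq2$, then
\begin{equation}\label{cpos}
\sum_i\nu_{\alpha_i}-\nu_\alpha=\e\,c(\e),\qquad c(0)=\sum_i\frac1{2\alpha_i\cdot\kappa}-\frac1{2\alpha\cdot\kappa}>0,
\end{equation}
with $c$ holomorphic near $0$.

\begin{proposition}\label{Pcont}
The amplitude $A_\mu(\e)$ is holomorphic on a disc around $m_0^2$. From the upper half of this disc it continues to a connected open subset of the upper half plane. There it has continuous boundary values on an interval $(0,\e_0)$, and these are given by \eqref{FA}.
\end{proposition}

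\begin{proof}
Let $\e_1$ be a point with $\im\e_1\geq0$ at which the inequalities of Lemma \ref{sub} hold, and at which $\nu_\alpha\notin\{0,\kappa_1,\dots,\kappa_n\}$ for $|\alpha|\ge3$. We show by induction that $u_\alpha\in X_\beta$ for each $\beta<\re\nu_\alpha(\e_1)$, for $\e$ close to $\e_1$.

By \eqref{subadd}, $G_\alpha\in X_\beta$ for some $\beta$ with $\re\nu_\alpha<\beta<\re\nu_\alpha+b$. By (R2), $F_\alpha$ lies in the same space. So $A_\alpha$ converges, and (R1) gives the claim for $u_\alpha$. All these objects are holomorphic functions of the numbers $\nu_{\alpha'}$.

By (NR) this applies at $m_0^2$, where the $\nu_\alpha$ are holomorphic in $\e$. By \eqref{nu0} it applies on some interval $(0,\e_0)$. By continuity of the $\nu_\alpha$, it applies at all nonreal points of a sufficiently thin region lying directly above $(0,m_0^2]$.
\end{proof}

\section{Expansion at Zero Mass}\label{zero}

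Let $h>0$ be small, and put
\[
\xi=\e/h,\qquad y=hr,\qquad a_\alpha=re^{\nu_\alpha r}u_\alpha .
\]
Here $\nu_\alpha$ is the branch that is holomorphic at $\e=0$. All estimates are uniform in $\theta$ and for bounded $\psi$.

\subsection{Estimates for $a_\alpha$}

\begin{lemma}\label{apriori}
There is $C_0$ such that the following hold for every $\gamma$.
\begin{itemize}
\item[(a)] At $y=1$, $\cL^\gamma a_\alpha$ extends holomorphically to the annulus $\frac14<|\xi|<4$, and is $O(h^{-C_0})$ there.
\item[(b)] For real $\xi\in[1,2]$, $\cL^\gamma a_\alpha=O(h^{-C_0})$ on $y\ge1$, and $a_\mu\to A_\mu$ as $y\to\infty$.
\end{itemize}
For $|\alpha|=1$ these bounds hold with $O(1)$.
\end{lemma}

\begin{proof}
The case $|\alpha|=1$ is Lemma \ref{tail}. Below, the exponent $C$ may grow with $\alpha$, but it does not depend on the number of derivatives.

(a) Put $\beta_\alpha=\alpha\cdot\kappa-K_0|\alpha|h$, with $K_0$ so large that $\re\nu_\alpha\ge\beta_\alpha+h$ on the annulus. These weights are additive in $\alpha$. We show by induction that $u_\alpha=O(h^{-C})$ in $Y_{\beta_\alpha}$.

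The induction hypothesis gives $G_\alpha=O(h^{-C})$ in $Y_{\beta_\alpha}$. We have
\[
Vu_\alpha=(1+VR_0(\nu_\alpha))^{-1}VR_0(\nu_\alpha)G_\alpha .
\]
By (R1), $VR_0G_\alpha=O(h^{-C})$ in the fixed space $X_{\alpha\cdot\kappa+b/2}$. On this space the inverse has at worst a pole at $\nu=\alpha\cdot\kappa$. By \eqref{nu0}, $|\nu_\alpha-\alpha\cdot\kappa|\approx h$. Hence $u_\alpha=R_0(G_\alpha-Vu_\alpha)$ is holomorphic in $\xi$ and is $O(h^{-C})$ in $X_{\beta_\alpha}$.

Elliptic estimates on unit balls give the same bound for every $\p^{\gamma'}u_\alpha$. Therefore
\begin{equation}\label{Vu}
Vu_\alpha=O(h^{-C})\quad\text{in }Y_{\alpha\cdot\kappa+b/2}.
\end{equation}
One more application of (R1) closes the induction. Evaluating at $r=1/h$ gives (a).

(b) Suppose $|\cL^\gamma u_{\alpha'}|\lesssim h^{-C}\langle r\rangle^{-1}e^{-\nu_{\alpha'}r}$ for the smaller indices $\alpha'$. By \eqref{cpos} and \eqref{Vu}, $\cL^\gamma F_\alpha=O(h^{-C})$ in $X_{\nu_\alpha+c'h}$ for some $c'>0$. Now (R3) gives the same bound for $\alpha$, and also the limit.
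\end{proof}

\subsection{The radial equation}
Let $\xi\in[1,2]$ and $y\ge1$. In the new variables, \eqref{rec} reads
\begin{equation}\label{ode}
2\nu_\alpha\p_ya_\alpha=h\p_y^2a_\alpha+\frac h{y^2}\Delta_Sa_\alpha-\frac Vh a_\alpha
+\sum_kf_k\frac{h^{k-2}}{y^{k-1}}\sum_{\alpha_1+\dots+\alpha_k=\alpha}e^{-c\xi y}a_{\alpha_1}\cdots a_{\alpha_k},
\end{equation}
with $c$ as in \eqref{cpos}. For $|\alpha|=1$ the last sum is empty.

Write $\mathcal O_\alpha(h^J)$ for a function whose derivatives $\p_y^l\cL^\gamma$, $l\geq0$, are all $O(h^{J-C_0|\alpha|}y^{-2})$. Note that $V(y\theta/h)$ and all its derivatives in $y$ and $\theta$ are $O(h^Jy^{-2})$ for every $J$.

Write \eqref{ode} as $2\nu_\alpha\p_ya_\alpha-h\p_y^2a_\alpha=h\mathcal F_\alpha$. Since $a_\alpha$ is bounded,
\[
\p_ya_\alpha(y)=\int_0^\infty e^{-2\nu_\alpha s/h}\mathcal F_\alpha(y+s)\,ds .
\]
The function $\mathcal F_\alpha$ contains no $y$-derivatives of the unknowns. Induction on $l$, starting from Lemma \ref{apriori}(b), gives
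\begin{equation}\label{first}
\p_ya_\alpha=\mathcal O_\alpha(h).
\end{equation}

A \emph{monomial of type $\alpha$} is a product $P=\prod_i\cL^{\gamma_i}a_{\alpha_i}$ with $\sum\alpha_i=\alpha$. Put $\nu(P)=\sum\nu_{\alpha_i}$. A \emph{splitting of order $k$}, where $f_k\ne0$, replaces one index by $k$ admissible indices with the same sum.

Apply Leibniz' rule to $\p_yP$, and replace one factor $\p_ya_{\alpha_i}$ by one term of the last sum in \eqref{ode}, divided by $2\nu_{\alpha_i}$. We call the results the \emph{vertex terms} of $P$.

\begin{lemma}\label{expand}
For every $J\ge2$ and every monomial $P$ of type $\alpha$,
\begin{equation}\label{dP}
\p_yP=\sum h^j\,\mathfrak a(\xi,\e)\,y^{-p}e^{-c\xi y}P'+\mathcal O_\alpha(h^J).
\end{equation}
The sum is finite and has the following properties.
\begin{itemize}
\item[(i)] $j\ge1$ and $p\ge2$ are integers, and $\mathfrak a$ is a polynomial in $\xi$ with coefficients holomorphic near $\e=0$. None of these depends on $h$.
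\item[(ii)] The indices of the monomial $P'$ arise from those of $P$ by a possibly empty sequence of splittings, of orders $k_1,k_2,\dots$. Moreover $\e c=\nu(P')-\nu(P)$. Thus $c\equiv0$ if there is no splitting, and $c(0)>0$ otherwise.
\item[(iii)] The sum contains the vertex terms, for which $j=k_1-2$. All other terms have $j\ge1+\sum(k_i-2)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{first}, formula \eqref{dP} holds for $J=1$ with an empty sum. Assume it for some $J$. Differentiate the formula for $\p_ya_\alpha$ in $y$, and use the formulas for the $\p_yP'$. This expands $\p_y^2a_\alpha$ with error $\mathcal O_\alpha(h^J)$, in terms which have $j\ge\sum(k_i-2)$. Insert the expansion in \eqref{ode}, where it is multiplied by $h$. We obtain \eqref{dP} for $P=a_\alpha$ with $J+1$ in place of $J$. Applying $\cL^\gamma$ and Leibniz' rule gives the general case.
\end{proof}

Now write
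\[
A_\mu=a_\mu(1)+\int_1^\infty\p_ya_\mu\,dy,\qquad P'(y)=P'(1)+\int_1^y\p_yP'\,dy',
\]
and substitute \eqref{dP} $J$ times. Each substitution gains a factor $h$ and an integrable weight. With $C_1=C_0|\mu|$ we obtain
\begin{equation}\label{dyson}
A_\mu(h\xi)=\sum_{\rm chains}h^{j}\,\mathfrak a(\xi,h\xi)\,I(\xi)\,P\big|_{y=1}+O(h^{J-C_1}).
\end{equation}
A \emph{chain} is a sequence of $\ell\geq0$ terms of \eqref{dP}, called \emph{links}, leading from $a_\mu$ to the monomial $P$. The factor $h^j\mathfrak a$ is the product of the factors of the links, and
\begin{equation}\label{I}
I(\xi)=\int_{y_1>\dots>y_\ell>1}\ \prod_{i=1}^\ell y_i^{-p_i}e^{-c_i\xi y_i}\,dy .
\end{equation}

\subsection{The highest logarithm}

\begin{lemma}\label{logs}
In \eqref{I} let $p_i\ge2$. Suppose that $d'$ of the $c_i$ have positive real part and the others are zero. Then for $\xi>0$
\[
I(\xi)=\sum_{l=0}^{d'}(\log\xi)^lI_l(\xi,c),
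\]
where $I_l$ is holomorphic in $\xi\in\C\setminus0$ and in the nonzero $c_i$. If $d'=\ell$, then
\begin{equation}\label{top}
I_\ell=\frac1{\ell!}\prod_{i=1}^\ell\frac{(-1)^{p_i}(c_i\xi)^{p_i-1}}{(p_i-1)!}.
\end{equation}
\end{lemma}

\begin{proof}
A variable with $c_i=0$ can be integrated out explicitly. Since $p_i\geq2$, this only raises the exponents of the neighbouring variables. So we may assume $d'=\ell$. Then $I(\xi)=\xi^{\sum(p_i-1)}T_\ell(\xi)$, where
\[
T_0=1,\qquad T_i(t)=\int_t^\infty s^{-p_i}e^{-c_is}T_{i-1}(s)\,ds .
\]
Suppose $T_{i-1}$ is a polynomial of degree $i-1$ in $\log s$, with coefficients holomorphic on $\C\setminus0$ and constant leading coefficient $L$. Write $T_i(t)=T_i(1)-\int_1^t$, and integrate the Laurent series term by term. Only the residue raises the power of the logarithm. So $T_i$ has the same form with degree $i$, and its leading coefficient is $-L/i$ times the residue of $s^{-p_i}e^{-c_is}$ at $0$. Finally, $T_i(1)$ is holomorphic in $c$.
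\end{proof}

Let $d$ be the maximal number of successive splittings that can be applied to $\mu$. A splitting of order $k$ raises the number of indices by $k-1$. Every admissible index other than a unit vector can be split. So a sequence of $d$ splittings ends in unit vectors, and
\[
\sum_{i=1}^d(k_i-2)=|\mu|-1-d=:d_* .
\]
If $|\mu|$ is odd, maximality forces all $k_i=3$. If $|\mu|$ is even, some $k_i$ is even, and maximality forces one $k_i$ to equal $k_*$ and all others to equal $3$. In both cases \emph{the collection of orders $k_i$ is the same for all such sequences}.

Put
\[
\Pi_\psi(\theta)=\prod_jg_{\psi_j}(\theta)^{\mu_j}.
\]

\begin{proposition}\label{Pexp}
Fix $J\geq2$ with $J>d$. For small $h$ and $\xi\in[1,2]$,
\[
A_\mu(h\xi)=\sum_{l=0}^d(\log\xi)^lR_l(\xi)+O(h^{J-C_1}).
\]
The $R_l$ depend on $h$ and $J$. They are polynomials in $\psi$ of multidegree $\mu$, and are holomorphic and $O(h^{-C_1})$ on $\frac14<|\xi|<4$. Moreover
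\begin{equation}\label{lead}
R_d(1)=h^{d_*}\big(\mathfrak c\,\Pi_\psi+o(1)\big)\qquad\text{as }h\to0,
\end{equation}
with $\mathfrak c\ne0$. The exponent $C_1$ does not depend on $J$.
\end{proposition}

\begin{proof}
A link with $c\not\equiv0$ contains a splitting, so a chain has at most $d$ such links. All assertions except \eqref{lead} now follow from \eqref{dyson} and Lemmas \ref{apriori}(a) and \ref{logs}.

A chain contributes to $R_d$ only if it has $d$ links with $c\not\equiv0$. Each of these then contains exactly one splitting, and $P$ contains only unit indices. Hence $P|_{y=1}=O(1)$. By Lemma \ref{expand}(iii), the chain has $j\ge d_*$, with equality exactly when it consists of $d$ vertex terms.

For such a chain, $P=\prod a_{e_j}^{\mu_j}$, whose value at $y=1$ tends to $\Pi_\psi$ by Lemma \ref{tail}. By \eqref{ode} and \eqref{top}, its coefficient in $h^{-d_*}R_d(1)$ tends to a positive multiple of
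\[
\prod_{i=1}^d(-1)^{k_i-1}f_{k_i}\,c_i(0)^{k_i-2}.
\]
All $c_i(0)$ are positive, and the collection of orders $k_i$ is fixed. So these numbers are nonzero and have the same sign. At least one such chain exists, and therefore $\mathfrak c\ne0$.
\end{proof}

\section{Monodromy Argument}\label{mono}

\subsection{Elimination of $\psi$}
Only the $\psi_j$ with $\mu_j>0$ enter $A_\mu$. If they are all nonzero, then $\Pi_\psi\not\equiv0$, because it is a product of nonzero analytic functions on $S^2$. The product $\mathbb P$ of the projective spaces of these $E_j$ is compact. So there are points $\theta_1,\dots,\theta_L$ such that $\psi\mapsto(\Pi_\psi(\theta_i))_{i\leq L}$ has no zero on $\mathbb P$.

Let $\mathcal P$ be the finite dimensional space of $\C^L$-valued polynomials in $\psi$ of multidegree $\mu$. Evaluating at the $\theta_i$, we regard $\Pi$, $A_\mu(\e)$ and $R_l(\xi)$ as elements of $\mathcal P$.

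The projection $\mathcal P\times\mathbb P\to\mathcal P$ maps Zariski closed sets to Zariski closed sets \cite[Chapter I, \S5.2]{Sh}. Hence the elements of $\mathcal P$ that have a zero on $\mathbb P$ form an algebraic cone. It contains $0$ but not $\Pi$. Choose a homogeneous polynomial $\Res$ on $\mathcal P$, of degree $q\geq1$, which vanishes on this cone and has $\Res(\Pi)\ne0$. Put
\[
D(\e)=\Res(A_\mu(\e)).
\]
By \eqref{Gam}, if $m$ is near $m_0$ and $D(m^2)\ne0$, then (FGR) holds for $\mu$.

\begin{proposition}\label{PD}
$D$ does not vanish identically near $m_0^2$.
\end{proposition}

\begin{proof}
Otherwise $D=0$ on $(0,\e_0)$, by Proposition \ref{Pcont}. Fix a large $J$, and on the rectangle $|\re\sigma|<1$, $|\im\sigma|<2\pi(qd+1)$ define
\[
\tilde D(\sigma)=\Res\Big(\sum_{l=0}^d\sigma^lR_l(e^\sigma)\Big).
\]
By Proposition \ref{Pexp}, $\tilde D$ is holomorphic and $O(h^{-qC_1})$ on the rectangle. Since $D(h\xi)=0$ for $\xi\in[1,2]$, it is $O(h^{J-qC_1})$ on the segment $[0,\log2]$. The two constants theorem gives
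\[
\tilde D(2\pi i\ell)=O(h^{\vartheta J-qC_1}),\qquad \ell=0,1,\dots,qd .
\]
Here $\vartheta>0$ is a lower bound for the harmonic measure of the segment at these points. It does not depend on $J$ or $h$.

The quantity $\tilde D(2\pi i\ell)=\Res\big(\sum_l(2\pi i\ell)^lR_l(1)\big)$ is a polynomial in $\ell$ of degree at most $qd$. Its coefficient of $\ell^{qd}$ is $(2\pi i)^{qd}\Res(R_d(1))$. Taking the finite difference of order $qd$ and using \eqref{lead}, we find
\[
h^{qd_*}\big(\mathfrak c^q\Res(\Pi)+o(1)\big)=O(h^{\vartheta J-qC_1}).
\]
If $\vartheta J>q(C_1+d_*)$, this is false as $h\to0$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{T1}}
Let $\mathcal E$ be the union of $\mathcal E_0$ and the set of other masses at which (FGR) fails. The set $\cM$ is finite and locally constant off $\mathcal E_0$. By Proposition \ref{PD}, every $m_0\notin\mathcal E_0$ has a punctured neighbourhood disjoint from $\mathcal E$. So $\mathcal E$ accumulates in $(\kappa_1,\infty)$ only at points of the locally finite set $\mathcal E_0$. It is therefore closed and countable. \qed

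\section{Forward $H^1$ Scattering}\label{scat}

From now on we assume (V2) and fix $m\notin\mathcal E$. The linear estimates we use are collected in Appendix \ref{app}. For $z=(z_j)\in\bigoplus E_j$ with $|z|\le1$, put
\[
M(z)=\sum_{\mu\in\cM}\prod_j\|z_j\|^{\mu_j}.
\]
Since $\cM$ contains a multiple of each $e_j$, we have $|z|^N\lesssim M\lesssim|z|^3$. By (FGR), homogeneity and compactness,
\begin{equation}\label{coer}
\sum_{\mu\in\cM}\Gamma_\mu(z)\gtrsim M(z)^2 .
\end{equation}

\subsection{The refined profile}
In this section $\beta$ is a multi-index. A polynomial in $z,\bar z$ has \emph{bidegree} $(\alpha,\beta)$ if it is homogeneous of degree $\alpha_j$ in $z_j$ and of degree $\beta_j$ in $\bar z_j$. Its \emph{type} is $\alpha+\beta$. A polynomial of resonant type is $O(M)$, and it is $O(|z|M)$ if its type is not in $\cM$. Vector fields act on polynomials as real derivations.

\begin{proposition}\label{prof}
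There are a real Schwartz-valued polynomial $\Phi(z)=2\re\sum z_j+O(|z|^3)$ and a polynomial vector field $Z=(Z_j)$ with the following properties. The difference $Z_j-i\O_jz_j$ contains only bidegrees $(\beta+e_j,\beta)$ with $\beta\ne0$. In every Schwartz seminorm,
\[
\mathcal R:=f(\Phi)-B^2\Phi-Z^2\Phi=\cG+O(|z|M),\qquad \cG=\sum_{\alpha+\beta\in\cM}G_{\alpha\beta}(z).
\]
Here $G_{\alpha\beta}$ has bidegree $(\alpha,\beta)$, and $G_{\mu0}(z)=G_\mu(z)$.
\end{proposition}

\begin{proof}
We determine the coefficients $\Phi_{\alpha\beta}$ and $Z_{\alpha\beta}$ of admissible nonresonant type by induction on the degree. The linear part of $Z$ multiplies a term of bidegree $(\alpha,\beta)$ by $i(\alpha-\beta)\cdot\O$. The rest of $Z$ adds $(\beta',\beta')$ with $\beta'\neq0$ to the bidegree. So the Taylor series of $\mathcal R$ contains only admissible types.

Its linear term vanishes. If $\alpha-\beta\ne\pm e_j$ for all $j$, its term of bidegree $(\alpha,\beta)$ is
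\[
G_{\alpha\beta}-\big(B^2-((\alpha-\beta)\cdot\O)^2\big)\Phi_{\alpha\beta},
\]
where $G_{\alpha\beta}$ depends only on coefficients of lower degree. For nonresonant types the operator is invertible by (NR), and we make this term vanish.

If $\alpha-\beta=e_j$, there is the additional term $-2i\O_jZ_{\alpha\beta}$. We use it to cancel the $E_j$-component of $G_{\alpha\beta}$, and solve for $\Phi_{\alpha\beta}\perp E_j$. The case $\alpha-\beta=-e_j$ is the complex conjugate. The solutions are Schwartz functions, as one sees by writing the equations in terms of $R_0$.

All remaining terms have resonant type. The remainder of the Taylor expansion of $f$ to order $N$ is $O(|z|^{N+1})=O(|z|M)$. For $\beta=0$ the nonlinear part of $Z$ does not contribute, and the recursion is \eqref{rec}.
\end{proof}

Let $W'=f$ with $W(0)=0$. The conserved energy
\[
\mathcal H(\vec u)=\tfrac12\|Bu\|_{L^2}^2+\tfrac12\|\p_tu\|_{L^2}^2-\int W(u)\,dx
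\]
is coercive near $0$. So small solutions are global and satisfy $\|\vec u\|_{H^1\times L^2}\lesssim\d$.

Put $\vec\Phi=(\Phi,Z\Phi)$. The map $z\mapsto P_d\vec\Phi(z)$ is a local diffeomorphism at $0$. We may therefore write
\[
\vec u=\vec\Phi(z(t))+\vec\eta,\qquad \vec\eta=(\eta_1,\eta_2),\qquad P_d\vec\eta=0,\qquad |z|\approx\|P_d\vec u\|_{L^2}.
\]
With $\mathfrak z=\dot z-Z(z)$, equation \eqref{KG} becomes
\begin{equation}\label{eta}
\p_t\vec\eta=\big(\eta_2,\ -B^2\eta_1+\mathcal R+f(\Phi+\eta_1)-f(\Phi)\big)-D\vec\Phi(z)\mathfrak z .
\end{equation}
By (F),
\begin{equation}\label{nl}
|f(\Phi+\eta_1)-f(\Phi)|\lesssim\Phi^2|\eta_1|+|\eta_1|^3 .
\end{equation}

Put $v=\eta_2+iB\eta_1$, so that $|z|+\|v\|_{L^2}\lesssim\d$. Let $L^{2,s}=\langle x\rangle^{-s}L^2$. Applying $P_d$ to \eqref{eta}, and using $\|\eta_1\|_{L^6}\lesssim\d$, gives
\begin{equation}\label{mod}
|\mathfrak z|\lesssim M+\d^2\|v\|_{L^{2,-2}} .
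\end{equation}
Since $P_cD\vec\Phi=O(|z|^2)$, applying $P_c$ gives
\begin{equation}\label{veq}
\p_tv=iBv+P_c(\cG+\cN),\qquad \cN=\cN_0+f(\Phi+\eta_1)-f(\Phi),
\end{equation}
where $\cN_0=O(\d M+\d^2|\mathfrak z|)$ in every Schwartz seminorm.

\subsection{The auxiliary function $w$}
For $T_1\le t$ define
\begin{equation}\label{w}
w(t)=\int_{T_1}^te^{iB(t-s)}P_c\cG(z(s))\,ds .
\end{equation}

\begin{lemma}\label{damp}
If $\d$ is small, then for all $T_1<T_2$
\[
\int_{T_1}^{T_2}M^2dt\lesssim\|w(T_2)\|_{L^2}^2+M(T_1)^2+M(T_2)^2+\d^4\int_{T_1}^{T_2}\|v\|_{L^{2,-2}}^2dt .
\]
\end{lemma}

\begin{proof}
The $G_{\alpha\beta}$ take values in a fixed finite dimensional space $\mathcal V$ of Schwartz functions. Put $\varpi_{\alpha\beta}=(\alpha-\beta)\cdot\O$. Along the solution,
\[
\tfrac d{dt}G_{\alpha\beta}=i\varpi_{\alpha\beta}G_{\alpha\beta}+O\big(\d^2(M+|\mathfrak z|)\big).
\]
Let $\hat G(\tau)=\int_{T_1}^{T_2}e^{-i\tau t}G\,dt$. Integration by parts and Plancherel's theorem give, for each $\iota>0$,
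\begin{equation}\label{conc}
\int_{|\tau-\varpi_{\alpha\beta}|\ge\iota}|\hat G_{\alpha\beta}|^2d\tau\le C_\iota\Theta,\qquad
\Theta=M(T_1)^2+M(T_2)^2+\d^4\int_{T_1}^{T_2}(M^2+|\mathfrak z|^2)\,dt .
\end{equation}

If $\varpi_{\alpha\beta}=\mu\cdot\O$ with $\mu\in\cM$, then $\alpha-\beta=\mu$ by (NR). So $\alpha+\beta=\mu+2\beta$, and minimality forces $\beta=0$. Hence, for small $\iota$, the intervals $U_\mu=\{|\tau-\mu\cdot\O|<\iota\}$ are disjoint, lie in $(m,\infty)$, and are at distance at least $\iota$ from all the other frequencies.

The form $Q_\tau(G)=\langle\d(B-\tau)G,G\rangle$ on $\mathcal V$ is nonnegative and continuous in $\tau>m$. By the spectral theorem and \eqref{conc},
\[
\|w(T_2)\|_{L^2}^2=\int_m^\infty Q_\tau(\hat\cG(\tau))\,d\tau\ge\frac12\sum_\mu\int_{U_\mu}Q_\tau(\hat G_{\mu0}(\tau))\,d\tau-C_\iota\Theta .
\]
Replace $Q_\tau$ by $Q_{\mu\cdot\O}$ on $U_\mu$, extend each integral to $\R$ by \eqref{conc}, and use Plancherel's theorem again. This gives
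\[
\|w(T_2)\|_{L^2}^2\ge\pi\sum_\mu\int_{T_1}^{T_2}\Gamma_\mu(z)\,dt-o(1)\int_{T_1}^{T_2}M^2dt-C_\iota\Theta,
\]
where $o(1)\to0$ as $\iota\to0$. Fix $\iota$ small, and use \eqref{coer} and \eqref{mod}.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
On $[0,T]$ put
\[
\mathcal X=\|v\|_{L^2_tL^{2,-2}}+\|\eta_1\|_{L^3_tL^6},\qquad \Sigma=\|M\|_{L^2_t}.
\]
By \eqref{nl} and \eqref{mod},
\[
\|\cN\|_{L^2_tL^{2,2}+L^1_tL^2}\lesssim\d\Sigma+\d^2\mathcal X+\mathcal X^3 .
\]
So \eqref{A1} gives $\mathcal X\lesssim\d+\Sigma+\d^2\mathcal X+\mathcal X^3$.

Take $T_1=0$ in \eqref{w}. Then
\[
w(T)=v(T)-e^{iBT}v(0)-\int_0^Te^{iB(T-s)}P_c\cN\,ds .
\]
The first two terms are $O(\d)$ in $L^2$ by conservation of energy, and the third is controlled by \eqref{A1}. Lemma \ref{damp} now gives $\Sigma\lesssim\d+\d\Sigma+\d^2\mathcal X+\mathcal X^3$. A continuity argument in $T$ yields
\begin{equation}\label{global}
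\mathcal X+\Sigma\lesssim\d\qquad\text{on }[0,\infty).
\end{equation}
In particular $\int_0^\infty|z|^{2N}dt\lesssim\d^2$. Since $\dot z$ is bounded, $z(t)\to0$.

The source in \eqref{veq} lies in $L^2_tL^{2,2}+L^1_tL^2$ on $[0,\infty)$. By \eqref{A1}, $e^{-iBt}v(t)$ converges in $L^2$ to some $v_+$. The theorem follows with $S_1=\re v_+$ and $S_2=B^{-1}\im v_+$. \qed

\section{Decay Rates}

We now prove Theorem \ref{T3}. Put
\[
\chi(t)=\langle t\rangle^{-3/2},\qquad \cY(t)=\|v(t)\|_{L^\infty}+\|\eta_1(t)\|_{L^\infty},\qquad a=\tfrac1{N-1}\le\tfrac12 .
\]
Convolutions in time are taken over $[0,t]$. Note that $\chi*\chi\lesssim\chi$.

\subsection{Estimates for the radiation}

\begin{lemma}\label{point}
We have $\|v(t)\|_{H^K}\lesssim\d$, and
\begin{equation}\label{Y}
\|\cN\|_{W^{4,1}}\lesssim\d(M+\cY),\qquad \cY\lesssim\d\chi+\chi*M .
\end{equation}
\end{lemma}

\begin{proof}
Assume $\|v\|_{H^K}\le\d^{1/2}$ on $[0,T]$. We can write
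\[
f(\Phi+\eta_1)-f(\Phi)=\eta_1^3g_0+\Phi\eta_1^2g_1+\Phi^2\eta_1g_2,\qquad \eta_1^3g_0=f(\eta_1),
\]
where the $g_i$ are smooth functions of $(\Phi,\eta_1)$. Since $\|\eta_1^2\|_{H^4}\lesssim\cY\|\eta_1\|_{H^4}$, the first two terms are $O(\d\cY)$ in $W^{4,1}$. For the third, interpolate between $L^\infty$ and $W^{4N,\infty}$:
\[
|z|^2\|\eta_1\|_{W^{4,\infty}}\lesssim|z|^2\cY^{1-1/N}\lesssim\d(|z|^N+\cY)\lesssim\d(M+\cY).
\]
With \eqref{mod}, this proves the first bound in \eqref{Y}. Then \eqref{A2} gives $\cY\lesssim\d\chi+\chi*(M+\d\cY)$, and iteration gives the second. By \eqref{global}, $\|\cY\|_{L^2_t}\lesssim\d$.

Next apply \eqref{A1} to $B^Kv$. Here $B^K$ is a differential operator, since $K$ is even. Moser's inequality gives $\|f(\eta_1)\|_{H^K}\lesssim\cY^2\|\eta_1\|_{H^K}$. The space $H^K$ is an algebra on unit cubes. So, by elliptic regularity, the two terms containing $\Phi$ contribute
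\[
O\big(\d(\|B^Kv\|_{L^{2,-2}}+\|v\|_{L^{2,-2}})\big)
\]
in $L^{2,2}$. Both contributions are absorbed, and $\cG$, $\cN_0$ are controlled by \eqref{global}. We obtain $\|v\|_{H^K}\lesssim\d$, which closes the bootstrap.
\end{proof}

Define the energy of the bound states by $\cD(t)=\mathcal H(\vec u)-\mathcal H(\vec\eta)$. Expanding gives $\cD=\mathcal H(\vec\Phi)+O(|z|^3\cY+|z|\cY^3)$, with $\mathcal H(\vec\Phi)\approx|z|^2$. Hence
\begin{equation}\label{Dz}
|\cD|\lesssim|z|^2+\cY^6,\qquad |z|^2\le C(\cD+C\cY^6).
\end{equation}
In particular $\cD(t)\to0$. When we differentiate $\mathcal H(\vec\eta)$ using \eqref{eta} and \eqref{veq}, the terms $\int f(\eta_1)\eta_2$ cancel. This leaves
\begin{equation}\label{dD}
\dot\cD=-\re\langle v,\cG\rangle+O\big(\d\cY(M+\cY)\big).
\end{equation}

\subsection{The upper bound}
For $T\ge0$ put
\[
I(T)=\int_T^\infty M^2dt,\qquad \cK(T)=\d^2\langle T\rangle^{-2}+\int_0^T\langle T-s\rangle^{-3/4}M(s)^2ds .
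\]
The influence of times before $T$ is measured by $b_T(t)=\d\chi(t)+\int_0^T\chi(t-s)M(s)\,ds$. The Minkowski and Cauchy--Schwarz inequalities give $b_T(T)^2+\|b_T\|^2_{L^2(T,\infty)}\lesssim\cK(T)$.

Take $T_1=T$ in \eqref{w}. By \eqref{Y} and \eqref{A2}, for $t\ge T$
\[
\cY\lesssim b_T+\chi*(M1_{[T,\infty)}),\qquad \|v-w\|_{L^\infty}\lesssim b_T+\d\,\chi*(M1_{[T,\infty)}).
\]
Therefore, with $I=I(T)$ and $\cK=\cK(T)$,
\[
\cY(T)^2\lesssim\cK,\qquad \int_T^\infty\cY^2dt\lesssim I+\cK,\qquad \int_T^\infty\|v-w\|_{L^\infty}^2dt\lesssim\cK+\d^2I .
\]
Since $\frac d{dt}\frac12\|w\|_{L^2}^2=\re\langle w,\cG\rangle$, equation \eqref{dD} gives
\[
\tfrac12\|w(T_2)\|_{L^2}^2=\cD(T)-\cD(T_2)+O\big(\d(I+\cK)+\sqrt{I\cK}\big).
\]
Insert this in Lemma \ref{damp}, let $T_2\to\infty$, and use \eqref{Dz}. This proves the first of the bounds
\begin{equation}\label{two}
I(T)\lesssim|z(T)|^2+\cK(T),\qquad |z(T)|^2\lesssim I(T)+\cK(T).
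\end{equation}
The second follows by integrating \eqref{dD} over $(T,\infty)$.

Let $T\ge1$. By \eqref{global}, the mean of $\cK$ over $[T,2T]$ is $O(T^{-3/4})$. By H\"older's inequality, the mean of $|z|^2$ is $O((I(T)/T)^{1/N})$. Averaging the first bound in \eqref{two} gives
\[
I(2T)\lesssim(I(T)/T)^{1/N}+T^{-3/4}.
\]
Since $(a+1)/N=a$, the function $\tilde I(T)=T^aI(T)$ satisfies $\tilde I(2T)\le C(\tilde I(T)^{1/N}+1)$. So it is bounded, uniformly in $\d$.

It follows that $\cK(T)\lesssim T^{-3/4}+I(T/2)\lesssim T^{-a}$, and \eqref{two} gives $|z(T)|^2\lesssim T^{-a}$. Together with $|z|\lesssim\d$, this is $|z|\lesssim\rb$. Then \eqref{Y} gives $\cY\lesssim\d\chi+\rb^3$. Since $P_cu=\eta_1+P_c\Phi$, both upper bounds follow.

\subsection{The lower bound}
Now assume $|\mu|=N$ for all $\mu\in\cM$, so that $M\lesssim|z|^N\lesssim\rb^N$. Constants may depend on $c_0$. By \eqref{dD} and \eqref{Y},
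\[
|\dot\cD|\le C_2(M^2+\chi*M^2+\d^3\chi)
\]
for some $C_2$. Put
\[
\bar\chi(t)=\int_t^\infty\chi\,ds\approx\langle t\rangle^{-1/2},\qquad \tilde\cD=\cD-C_2\,\bar\chi*M^2-C_2\d^3\bar\chi .
\]
Then $\frac d{dt}\tilde\cD\ge-C|z|^{2N}$.

Splitting the convolution at $t/2$ gives
\[
\bar\chi*M^2\lesssim\langle t\rangle^{-1/2}\min(\d^2,t\d^{2N})+t^{1/2}\rb^{2N}\lesssim\d^2\rb^2 .
\]
The last inequality is checked separately for $t\le\d^{2-2N}$, where $\rb\approx\d$, and for $t\ge\d^{2-2N}$, where $\rb^2\approx t^{-a}$. Also $\d^3\bar\chi+\cY^6\lesssim\d\rb^2$. By \eqref{Dz}, $\tilde\cD$ is comparable to $|z|^2$ up to an error $O(\d\rb^2)$.

Fix a small $c>0$, and let $\d\ll c$. Since $|z(0)|\gtrsim\d$, we have $\tilde\cD(0)>c\rb(0)^2$. At a first time when $\tilde\cD=c\rb^2$, we would have $|z|^2\lesssim c\rb^2$, and hence
\[
\tfrac d{dt}\tilde\cD\ge-Cc^N\rb^{2N}>-ca\rb^{2N}=\tfrac d{dt}(c\rb^2).
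\]
This is impossible. Thus $\tilde\cD>c\rb^2$ for all $t$, and so $|z|\gtrsim\rb$. \qed

\appendix
\section{Linear Estimates}\label{app}

Assume (V1), (V2) and $m>\kappa_1$. The following facts are standard, and we indicate their sources.

Conjugation by the weights $\langle\iota x\rangle^l$, with $\iota$ small, shows that $(B^2+s^2)^{-1}$ has norm $O(\langle s\rangle^{-2})$ on each $L^{2,l}$. Since $B^{-1}=\frac2\pi\int_0^\infty(B^2+s^2)^{-1}ds$, the operator $B^{-1}$ is bounded on these spaces, and $B^{\pm1}$ preserve the Schwartz class.

If $\p_tv=iBv+P_cF$ and $v(0)\in P_cL^2$, then on any interval $[0,T]$
\begin{equation}\label{A1}
\|v\|_{L^\infty_tL^2}+\|v\|_{L^2_tL^{2,-2}}+\|B^{-1}v\|_{L^3_tL^6}\lesssim\|v(0)\|_{L^2}+\|F\|_{L^2_tL^{2,2}+L^1_tL^2}.
\end{equation}
Indeed, the limiting absorption principle \cite{Ag,JK} states that
$\|(H-\zeta)^{-1}P_c\|_{L^{2,2}\to L^{2,-2}}\lesssim\langle\zeta\rangle^{-1/2}$ for $\zeta\notin[0,\infty)$. For $\re\tau\ge0$ we have
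\[
(B-\tau)^{-1}=2\tau(B^2-\tau^2)^{-1}+(B+\tau)^{-1},
\]
and for $\re\tau<0$ the resolvent is bounded on $L^2$. So $(B-\tau)^{-1}P_c$ is uniformly bounded from $L^{2,2}$ to $L^{2,-2}$ for $\tau\notin\R$. Kato's theory of smooth operators \cite{Ka} then gives the first two bounds in \eqref{A1}.

By Yajima's theorem \cite{Y}, the wave operators of $H$ and their adjoints are bounded on $L^p$ for $1\le p\le\infty$. They transfer the free $L^3_tL^6$ Strichartz estimate \cite{NS} to $B^{-1}e^{iBt}P_c$. The inhomogeneous bound follows from the Christ--Kiselev lemma \cite{CK} and Minkowski's inequality.

The free dispersive estimate transfers in the same way:
\begin{equation}\label{A2}
\|e^{iBt}B^{-l}P_cF\|_{L^\infty}\lesssim\langle t\rangle^{-3/2}\|F\|_{L^1},\qquad l=4,5 .
\end{equation}
We apply it to $B^4(\cG+\cN)$, $B^4\eta_2(0)$, $B^4\eta_1(0)$ and $B^6\eta_1(0)$.

\end{document}
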